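# No flat bands in two dimensions: perforated domains, waveguides with obstacles, and covers of compact surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal cover of a compact surface, possibly with boundary. Suppose that a finite-index subgroup of the deck group maps onto $\mathbb Z$. We prove that periodic Schrödinger operators on $X$ have no $L^2$ eigenfunctions. No assumption of symmetry, smallness, curvature or genericity is needed. Consequently, periodic planar waveguides with obstacles, periodically perforated planes and $\mathbb Z^d$-covers of compact surfaces have purely absolutely continuous spectrum. Also, the Laplacian on a noncompact universal cover of a closed Riemannian surface has no eigenvalues.

## 1. Introduction

A basic question about a periodic elliptic operator is whether it can have an $L^2$ eigenfunction, that is, a flat band [K]. In two dimensions the known general results rely on flattening the space conformally to a plane, strip or cylinder. Holes and handles make this impossible.

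The question arises already for the Laplacian in a straight strip with a periodic row of obstacles. Qiu, Lin, Xie and Zhang assume that their Dirac energy is not an eigenvalue of this operator, and record the absence of point spectrum as an open question [QLXZ, Assumption 1.1(3) and Remark 1.3].

### Previous results

**Euclidean space.** Thomas [T] proved absolute continuity for periodic $-\Delta+V$. In $\mathbb R^2$, magnetic potentials and variable metrics were treated by Birman–Suslina [BS], Morame [Mo] and Shargorodsky–Sobolev [SS]. Fu and Huang [FH] recently excluded flat bands for generic coefficients in $\mathbb R^d$.

**Periodic domains.** Absolute continuity is known for simply connected planar waveguides (Sobolev–Walthoe [SW]; see also [SS]). It is also known under reflection symmetry hypotheses (Friedlander [F1, F2]). Kuchment and Taskinen announced it for periodically perforated $\mathbb R^n$ in a 2021 conference abstract [KT]. I know of no published proof of that announcement.

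**Abelian covers.** There is no singular continuous spectrum (Gruber [Gr]). Sunada excluded eigenvalues on the maximal abelian cover when the base has a circle action with parallel generator; see [LPPV, §2]. Among surfaces, this condition allows only flat ones. In higher dimensions eigenvalues do occur (Kobayashi–Ono–Sunada [KOS]).

**Universal covers.** Absence of eigenvalues for the Laplacian on simply connected manifolds is known under additional geometric hypotheses, as in Donnelly–Garofalo [DG].

**Graphs.** Eigenvalues were recently excluded for maximal abelian covers of regular graphs [LMST] and for regular hyperbolic tilings [N].

### New results

Call a signed measure $\mu$ a *Frostman measure* if $|\mu|(B(x,r))\le Cr^\kappa$ for some $C$, some $\kappa\in(0,1]$, and all $x$ and $r\le1$. Examples are $V\,dx$ with $V\in L^p$, $p>1$, and bounded densities on Lipschitz curves. The latter give Robin conditions and $\delta$-interactions.

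Fix the following data.

- $M$ is a compact connected Lipschitz surface, meaning that its transition maps are locally bi-Lipschitz. It may have boundary and need not be orientable.
- $g$ is a measurable Riemannian metric on $M$, locally bounded above and below in charts.
- $\mu$ is a real Frostman measure on $M$.
- $\partial_D\subset\partial M$ is a finite, possibly empty, union of boundary components and nondegenerate closed arcs.
- $X\to M$ is a connected normal cover with deck group $\Gamma$.

Lift these data to $X$. Let $H$ be the self-adjoint operator in $L^2(X,\mathrm{vol}_g)$ with quadratic form
$$
\int_X|du|_g^2\,d\mathrm{vol}_g+\int_X|u|^2\,d\mu,\qquad u\in H^1(X),\quad u|_{\partial_D}=0 .
$$

**Theorem 1.** *If some finite-index subgroup of $\Gamma$ maps onto $\mathbb Z$, then $H$ has no eigenvalues.*

The hypothesis holds for all infinite surface groups, all nontrivial free groups and all infinite finitely generated solvable groups.

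**Corollary 2.**

**(a)** *If $\Gamma=\mathbb Z^d$ with $d\ge1$, the spectrum of $H$ is purely absolutely continuous.*

**(b)** *Let $\Omega\subset\mathbb R^2$ be a connected Lipschitz domain, invariant under a lattice of translations of rank one or two that acts cocompactly on $\overline\Omega$. Let $A,\rho,V$ be real and periodic. Assume that $A\in C^2(\overline\Omega)$ is symmetric positive definite, that $\rho$ is measurable and bounded between positive constants, and that $V\in L^p_{\rm loc}(\overline\Omega)$ for some $p>1$. Then*
$$\rho^{-1}(-\operatorname{div}A\nabla+V)$$
*has purely absolutely continuous spectrum. The boundary condition may be Dirichlet, Neumann, Robin with a bounded real periodic coefficient, or a periodic mixture of these with finitely many arcs per period.*

**(c)** *Let $M$ be any closed Riemannian surface with infinite fundamental group, and let $V\in L^p(M)$ be real, $p>1$. Then $-\Delta+V$ has no eigenvalues on the universal cover. In particular, this holds on the hyperbolic plane for every such potential that is periodic under a cocompact surface group.*

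Part (b) answers the question recorded in [QLXZ], for obstacles of any Lipschitz shape.

Theorem 1 fails in dimension three, even for $\Gamma=\mathbb Z$. The standard example is $\mathbb R\times(\mathbb R/\mathbb Z)^2$ with the metric $dx^2+dy^2+(dz-x\,dy)^2$. This metric is invariant under $(x,y,z)\mapsto(x+1,y,z+y)$, and $e^{2\pi iz-\pi x^2}$ is an $L^2$ eigenfunction of its Laplacian.

We do not treat magnetic fields. For nonabelian $\Gamma$ we make no claim about singular continuous spectrum.

### Method

Our argument loosely resembles the strategy by which [QLXZ, §4] find interface modes. They reduce the spectral problem to an operator on an interface and isolate, in a singular limit, a finite-rank contribution from a degenerate point. They decide the limit problem with a conserved flux form. A stable count of solutions then leads back to the original problem.

Here the singular limit is Thomas's: we weight solutions by $e^{k\varphi}$, with $\varphi$ harmonic and $k\to\infty$. The degenerate points are the critical points of $\varphi$, which the topology forces to exist. The proof has three steps.

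1. The von Neumann dimension of the space of weighted solutions does not depend on $k$ (§3).
2. For suitable large $k$, most of this space is determined by finitely many Taylor coefficients at each critical point. These coefficients nearly satisfy an explicit reality condition (§§5–6).
3. The residue theorem, which plays the role of flux conservation, makes a certain quadratic form vanish on the limiting coefficients (§4). On coefficients satisfying the reality condition, that form is negative definite.

Several ideas are borrowed. Harmonic weights with critical points come from inverse problems [Bu, GT]. Quasiconformal coordinates were used for periodic operators in [SS]. Lemma 4 is inspired by work on twisted $L^2$-invariants [Li, Lü2].

## 2. Preliminaries

### 2.1. Frostman measures

For an invariant Frostman measure and every $\varepsilon>0$,
$$
\int_X|w|^2\,d|\mu|\le\varepsilon\|dw\|^2+C_\varepsilon\|w\|^2. \tag{1}
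$$
Unlabelled norms are $L^2$ or $\ell^2$ norms.

To prove (1), localize to a planar chart. The kernel $G_E$ of $(E-\Delta)^{-1}$ has a logarithmic singularity, so $\sup_x\int G_E(x-y)\,d|\mu|(y)\to0$ as $E\to\infty$. Schur's test then gives (1). By continuity, (1) defines a trace map $H^1\to L^2(|\mu|)$. It also shows that the form of $H$ is closed and semibounded.

On a Riemann surface, the equation
$$
\Delta u=u\mu \tag{2}
$$
means that $u\in H^1_{\rm loc}$ and $\int du\wedge *dw+\int uw\,d\mu=0$ for all test functions $w$. It is conformally invariant.

By Cauchy–Schwarz and (1), $u\mu$ is locally a Frostman measure, so its logarithmic potential is continuous. Hence solutions of (2) are continuous. For compact $F$ inside an open set $F'$ they satisfy
$$
\sup_F|u|\le C\|u\|_{H^1(F')}. \tag{3}
$$

### 2.2. Reduction to closed Riemann surfaces

Theorem 1 follows from the next statement.

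**Theorem 3.** *Let $M$ be a closed Riemann surface and $\mu$ a real Frostman measure on $M$. Let $X\to M$ be a connected normal cover whose group admits a nonzero homomorphism $\chi:\Gamma\to\mathbb R$. Then the only solution of (2) in $H^1(X)$ is zero.*

*Proof of Theorem 1 from Theorem 3.* Suppose $Hu=\lambda u$ with $u\neq0$. Replace $\mu$ by $\mu-\lambda\,\mathrm{vol}_g$, so that $\lambda=0$.

If there is a boundary, take four copies of $X$, indexed by $(\epsilon_1,\epsilon_2)\in\{\pm1\}^2$. Glue them along $\partial_D$ by changing $\epsilon_1$. Glue them along the closure of the remaining boundary by changing $\epsilon_2$. The result is a Lipschitz surface without boundary. Indeed, two half-discs meet at an ordinary boundary point. Four meet at an endpoint of $\partial_D$, and each is bi-Lipschitz to a quadrant.

Give each copy the metric $g$, add the four copies of $\mu$, and extend $u$ as $\epsilon_1u$. For a test function $w$ on the glued surface, the sum $\sum\epsilon_1w(\cdot,\epsilon_1,\epsilon_2)$ vanishes on $\partial_D$. The extension therefore solves the weak equation.

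Next pass to the orientation cover and choose one of its finitely many components. A finite-index subgroup of $\Gamma$ preserves this component and maps onto $\mathbb Z$. It acts freely, properly and cocompactly, and preserves orientation. We may thus assume that $M$ is closed and oriented and that $\chi$ exists.

The measurable Riemann mapping theorem gives $M$ a complex structure in which the Dirichlet integral of $g$ is the standard one. The new charts are quasiconformal with respect to the old ones. Quasiconformal maps and their inverses are locally Hölder and preserve $C\cap H^1_{\rm loc}$; see [AIM].

It follows that $\mu$, the old area measure and a new smooth area measure are all Frostman in both structures. By (1), the old and new $H^1(X)$ norms are equivalent on $C_c\cap H^1$, which is dense in both spaces. So the two spaces and their trace maps coincide. Now $u$ contradicts Theorem 3. ∎

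From now on we work in the setting of Theorem 3, with a fixed smooth conformal metric on $M$.

### 2.3. Von Neumann dimension

A *module* is a Hilbert space with a unitary $\Gamma$-action that embeds equivariantly and isometrically in $\ell^2(\Gamma)\otimes\mathcal K$ for some Hilbert space $\mathcal K$. Write $\operatorname{tr}$ for the von Neumann trace on equivariant operators. The dimension $\dim$ of a submodule is the trace of its orthogonal projection. We use the following standard facts [At; Lü1, Ch. 1].

**(D1)** Only the zero module has dimension zero. For a bounded equivariant map $T$ on a module $V$,
$$\dim V=\dim\ker T+\dim\overline{TV}.$$

**(D2)** If modules of finite dimension decrease to $0$, their dimensions tend to $0$. If equivariant projections have traces tending to $0$, they tend to $0$ strongly.

**(D3)** On $L^2$ sections over $X$, we have $\operatorname{tr}A=\operatorname{Tr}(1_{\mathcal F}A1_{\mathcal F})$ for $A\ge0$, where $\mathcal F$ is a fundamental domain. If $\Gamma$ acts freely on a set $I$ with finitely many orbits, the trace on $\ell^2(I)$ is the sum of one diagonal entry from each orbit.

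**(D4)** Let $D$ be an invariant first-order elliptic operator with smooth coefficients. Its minimal and maximal domains both equal $H^1$, and $\|v\|_{H^1}\le C(\|Dv\|+\|v\|)$. Spectral projections of $D^*D$, or of an invariant connection Laplacian, for bounded intervals have finite trace.

The dimension of a real module is that of its complexification, and (D1)–(D3) hold for real modules too. A complex module regarded as a real one has twice its complex dimension.

### 2.4. The weight

Hodge theory on $M$ gives a real harmonic function $\varphi$ on $X$ with $\varphi\circ\gamma=\varphi+\chi(\gamma)$. The form $\omega=2\partial\varphi$ descends to a nonzero holomorphic 1-form on $M$.

Let $Z\subset X$ be the zero set of $\omega$, which may be empty. Around each $p\in Z$ choose a coordinate disc $B_p=\{|z|<r_0\}$ on which
$$
\varphi=\varphi(p)+\operatorname{Re}z^{N},\qquad \omega=d(z^{N}),\qquad N=N_p\ge2 .
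$$
Choose these discs equivariantly, with disjoint closures, and with coordinates that extend to slightly larger discs.

## 3. Exponential weights do not change dimension

**Lemma 4.** *Let $L$ be a Hermitian line bundle on $M$. Let $T(s)$, $s\in\mathbb C$, be a polynomial family of bounded equivariant maps from $H^1(X;L)$ to a module. Suppose that for every $R$,*
$$
\|v\|_{H^1}\le C(\|T(0)v\|+\|v\|_{L^2}),\qquad 
\|(T(s)-T(0))v\|\le C_R\|v\|_{L^2}\quad(|s|\le R).
$$
*If $d(s)=\dim\ker T(s)$ depends only on $\operatorname{Re}s$, then $d$ is finite and constant.*

*Proof.* Fix $R$. Split $H^1=V'\oplus V''$, where $V'$ is the spectral subspace of the connection Laplacian for $[0,\Lambda]$. Then $\dim V'<\infty$, and $\|v\|_{L^2}\le\Lambda^{-1/2}\|v\|_{H^1}$ on $V''$. For large $\Lambda$, the map $T(0)$ is therefore bounded below on $V''$, and
$$\|(T(s)-T(0))v\|\le\tfrac12\|T(0)v\|\qquad(v\in V'',\ |s|\le R).$$

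Let $\Pi$ be the projection onto the closed space $T(0)V''$. Then $B(s)=\Pi T(s)|_{V''}$ is an isomorphism onto that space. Define
$$
A(s)=T(s)\bigl(1-B(s)^{-1}\Pi T(s)\bigr)\big|_{V'} .
$$
This family is holomorphic in $|s|<R$. The map $v\mapsto v-B(s)^{-1}\Pi T(s)v$ is an isomorphism from $\ker A(s)$ onto $\ker T(s)$. In particular $d(s)<\infty$.

For $0<\varepsilon<1/2$, put $Q=\varepsilon+A^*A$ on $V'$. Since $AQ^{-1}A^*\le1$,
$$
\partial_{\bar s}\partial_s\operatorname{tr}\log Q
=\operatorname{tr}\bigl(Q^{-1}(A')^*(1-AQ^{-1}A^*)A'\bigr)\ge0 .
$$
So $d_\varepsilon=(\operatorname{tr}\log Q)/\log\varepsilon$ is superharmonic. By the spectral theorem, the functions $d_\varepsilon$ are uniformly bounded and converge pointwise to $d$ as $\varepsilon\to0$.

Take real $a\ne b$. Consider a half-disc centred at $a$ that contains $b$ and has its diameter on $\operatorname{Re}s=a$. Choose $R$ so that its closure lies in $|s|<R$. Integrate $d_\varepsilon$ against harmonic measure at $b$ and let $\varepsilon\to0$. Since $d\ge0$,
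$$d(b)\ge d(a)\cdot(\text{harmonic measure of the diameter at }b).$$
The last factor tends to $1$ as the radius grows. Hence $d(b)\ge d(a)$, and symmetry gives equality. ∎

Apply the lemma to
$$
T(s)=e^{s\varphi}(-\Delta+\mu)e^{-s\varphi}
=-\Delta+\mu+2s\nabla\varphi\cdot\nabla-s^2|\nabla\varphi|^2:\ H^1\to H^{-1}.
$$
The first estimate follows from (1). The second holds because $\nabla\varphi\cdot\nabla$ maps $L^2$ boundedly to $H^{-1}$.

Each kernel is also closed in $L^2$. Multiplication by $e^{it\varphi}$ is unitary on $L^2$, commutes with $1_{\mathcal F}$, and maps $\ker T(s)$ onto $\ker T(s+it)$. By (D3), $d$ depends only on $\operatorname{Re}s$. We conclude:

**Corollary 5.** *For $k\in\mathbb R$, let $E_k$ be the space of real solutions $u$ of (2) with $e^{k\varphi}u\in H^1(X)$. Regard it as a real module through $u\mapsto e^{k\varphi}u$. Then $\delta=\dim E_k$ is finite and independent of $k$.*

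Our task is to prove that $\delta=0$.

## 4. Holomorphic forms and the residue identity

### 4.1. A recurrent sequence of weights

**Lemma 6.** *There are $k_j\to\infty$ and smooth functions $U_j:M\to S^1$ such that $W_j=U_je^{k_j\varphi}$ satisfies*
$$
W_j^{-1}dW_j=k_j\omega-i\beta_j ,
$$
*where the $\beta_j$ are real 1-forms on $M$ tending uniformly to $0$. Moreover, uniformly on all the discs $B_p$,*
$$
W_j=(1+o(1))\,e^{k_j\varphi(p)+k_jz^{N_p}} . \tag{4}
$$

*Proof.* Choose smooth maps $\theta_l:M\to\mathbb R/2\pi\mathbb Z$ whose differentials give a basis of $H^1(M;\mathbb R)$. Write $\operatorname{Im}\omega=d\Psi+\sum t_l\,d\theta_l$. For each of the finitely many zeros $p$ of $\omega$ on $M$, choose real representatives of the $\theta_l(p)$ and put $s_p=\Psi(p)+\sum t_l\theta_l(p)$.

Dirichlet's simultaneous approximation theorem gives $k_j\to\infty$ and integers $n_{lj}$ with $k_jt_l-n_{lj}\to0$ and $e^{ik_js_p}\to1$. Set
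$$
U_j=\exp\Bigl(ik_j\Psi+i\sum_l n_{lj}\theta_l\Bigr),\qquad 
\beta_j=\sum_l(k_jt_l-n_{lj})\,d\theta_l .
$$
The differential identity holds, and $U_j(p)\to1$. Integrating the identity from $p$ gives (4). ∎

Let $L$ be a holomorphic Hermitian line bundle on $M$. On its sections over $X$, put
$$
D=\bar\partial,\qquad D_j=W_j\bar\partial W_j^{-1}=\bar\partial+i\beta_j^{0,1}.
$$
The operator norm $\tau_j$ of $D_j-D$ tends to $0$. Let $P$ and $P_j$ be the projections onto the $L^2$ kernels. For $\eta>0$, put
$$Q^\eta=1_{(0,\eta]}(|D|),\qquad Q_j^\eta=1_{(0,\eta]}(|D_j|).$$
By (D2) and (D4), $\operatorname{tr}Q^\eta\to0$ as $\eta\to0$.

**Lemma 7.**

1. $\dim\ker D_j=\dim\ker D<\infty$.
2. *If $\tau_j\le\eta$, then* $\operatorname{tr}Q_j^\eta\le\operatorname{tr}Q^{2\eta}$.
3. *For every $h\in\ker D$, we have* $P_jh\to h$.

*Proof.* For the first claim, apply Lemma 4 to $e^{s\varphi}\bar\partial e^{-s\varphi}$, using $e^{it\varphi}$ as before. Then multiply by $U_j$.

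If $\tau_j\le\eta$, then $\|Dv\|\le2\eta\|v\|$ on the range of $P_j+Q_j^\eta$. So $P+Q^{2\eta}$ is injective on that range. The second claim follows from the first and (D1).

For the third, choose $\eta_j\to0$ with $\tau_j/\eta_j\to0$. The second claim and (D2) give $Q_j^{\eta_j}h\to0$. Also
$$\|(1-P_j-Q_j^{\eta_j})h\|\le\eta_j^{-1}\|D_jh\|\le\eta_j^{-1}\tau_j\|h\|\to0 .\qquad∎$$

### 4.2. Taylor coefficients at the critical points

Let $K$ be the canonical bundle. Let $\mathcal H_k$ be the space of holomorphic 1-forms $h$ on $X$ with $e^{k\varphi}h\in L^2$, regarded as a module through $h\mapsto e^{k\varphi}h$. For $L=K$ we have $\ker D=\mathcal H_0$ and $\ker D_j=W_j\mathcal H_{k_j}$.

Set
$$I=\{(p,a):p\in Z,\ 1\le a<N_p\},\qquad \mathcal J=\ell^2(I).$$
Fix $\nu\in(0,1)$ with $a/N_p\le\nu$ for all $(p,a)\in I$. On $B_p$, expand $h=\sum_{a\ge1}h_{p,a}z^{a-1}dz$. Define bounded equivariant maps $\mathcal H_k\to\mathcal J$ by
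$$
(J_kh)_{p,a}=e^{k\varphi(p)}h_{p,a},\qquad (S_kh)_{p,a}=k^{-a/N_p}(J_kh)_{p,a},
$$
the second for $k\ge1$ only.

Extend $J_0$ to a bounded equivariant map $J:L^2(X;K)\to\mathcal J$ by first projecting orthogonally onto holomorphic forms on each $B_p$. Multiplication by $e^{kz^{N_p}}$ does not change the coefficients indexed by $I$. So (4) gives, uniformly in $h\in\mathcal H_{k_j}$,
$$
\|J(W_jh)-J_{k_j}h\|\le o(1)\|W_jh\| . \tag{5}
$$

Define a bounded complex bilinear form on $\mathcal J$ by
$$
\mathcal B(x,y)=\sum_{p\in Z}\frac1{N_p}\sum_{a=1}^{N_p-1}x_{p,a}\,y_{p,N_p-a}.
$$

**Lemma 8.** *The map $J$ is injective on $\mathcal H_0$, and $\mathcal B(Jh,Jh')=0$ for all $h,h'\in\mathcal H_0$.*

*Proof.* If $Jh=0$, then $h/\omega$ is a holomorphic function. It lies in $L^2(X)$, since the maximum principle controls it near $Z$. By the mean value inequality it tends to zero at infinity. As $X$ is connected and noncompact, it vanishes.

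The quadratic differential $hh'$ is integrable. So $\sum_\gamma\gamma^*(hh')$ converges locally uniformly to a holomorphic quadratic differential on $M$. Divide it by $\omega$ and apply the residue theorem on $M$. This gives
$$0=\sum_{p\in Z}\operatorname{Res}_p(hh'/\omega)=\mathcal B(Jh,Jh').\qquad∎$$

The identity survives the rescaling $S_k$, although the coordinates are scaled at different rates.

**Proposition 9.** *Let $G_j=\overline{S_{k_j}\mathcal H_{k_j}}\subset\mathcal J$. If a subsequence of vectors $y_j\in G_j$ converges weakly to $y$, then $\mathcal B(y,y)=0$.*

*Proof.* Let $\nu_1<\dots<\nu_r$ be the distinct values of $a/N_p$. Let $\pi_l$ be the projection onto the coordinates with $a/N_p=\nu_l$. Put
$$
\mathcal H^{(l)}=\{h\in\mathcal H_0:\pi_nJh=0\text{ for }n<l\},\qquad 
G=\bigoplus_{l=1}^r\overline{\pi_lJ\mathcal H^{(l)}} .
$$
The kernel of $\pi_lJ$ on $\mathcal H^{(l)}$ is $\mathcal H^{(l+1)}$, and $\mathcal H^{(r+1)}=0$ by Lemma 8. By (D1) and Lemma 7,
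$$
\dim G=\dim\mathcal H_0=\dim\mathcal H_{k_j}\ge\dim G_j. \tag{6}
$$

*The form $\mathcal B$ vanishes on $G\times G$.* Let $h\in\mathcal H^{(l)}$ and $h'\in\mathcal H^{(n)}$. If $\nu_l+\nu_n\ne1$, then $\mathcal B(\pi_lJh,\pi_nJh')=0$ by the definition of $\mathcal B$. If $\nu_l+\nu_n=1$, this number equals $\mathcal B(Jh,Jh')$, because all other terms of the latter vanish. It is then zero by Lemma 8.

*Every vector of $G$ is a norm limit of vectors of $G_j$.* The conditions defining $\mathcal H^{(l)}$ say that $h$ vanishes on the lift of an effective divisor $\mathfrak d$ on $M$. Thus $h\in\mathcal H^{(l)}$ is a holomorphic section of $L=K(-\mathfrak d)$. It is square integrable as such, by the maximum principle near $Z$.

Lemma 7 for this $L$ gives $h_j\in\mathcal H_{k_j}$, vanishing on the same divisor, with $W_jh_j\to h$. By (5), $J_{k_j}h_j\to Jh$. Hence
$$
k_j^{\nu_l}S_{k_j}h_j=\sum_{n\ge l}k_j^{\nu_l-\nu_n}\pi_nJ_{k_j}h_j\longrightarrow\pi_lJh .
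$$
The claim follows by linearity and density.

*Conclusion.* Let $\Pi_j$ and $\Pi$ be the projections onto $G_j$ and $G$. We have shown that $\Pi_j\Pi\to\Pi$ strongly, so $\operatorname{tr}(\Pi_j\Pi)\to\dim G$ by (D3). By (6), the nonnegative numbers
$$\operatorname{tr}\bigl((1-\Pi)\Pi_j(1-\Pi)\bigr)=\dim G_j-\operatorname{tr}(\Pi_j\Pi)$$
tend to $0$. By (D3), $\Pi_j(1-\Pi)$ tends to $0$ on each coordinate vector, and hence strongly. For $x\perp G$ we get $\langle y,x\rangle=\lim\langle y_j,\Pi_jx\rangle=0$. So $y\in G$, and $\mathcal B(y,y)=0$. ∎

## 5. Local analysis at large $k$

For $(p,a)\in I$, put $c_{p,a}=\int_0^\infty e^{-t^{N_p}}t^{a-1}dt>0$. Define a bounded real-linear map $\sigma$ on $\mathcal J$ by
$$
(\sigma x)_{p,a}=-\frac{c_{p,N_p-a}}{c_{p,a}}\;\overline{x_{p,N_p-a}} .
$$
The decisive sign is the following:
$$
x=\sigma x\quad\Longrightarrow\quad
\mathcal B(x,x)=-\sum_{(p,a)\in I}\frac{c_{p,a}}{N_p\,c_{p,N_p-a}}\,|x_{p,a}|^2 . \tag{7}
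$$

Fix a compact set $F\subset X$ with $\Gamma F=X$. Fix a relatively compact open set $F'$ containing $F$ and all $\overline{B_p}$ with $p\in Z\cap F$.

**Proposition 10.** *For every $\varepsilon>0$ there are $k_\varepsilon$ and $C_\varepsilon$ with the following property. Let $k\ge k_\varepsilon$, let $u$ be a real solution of (2) on $X$, and let $h\in\mathcal H_k$. Let $y$ consist of the coordinates of $S_kh$ with $p\in Z\cap F$, and put*
$$
m=\sup_{F'}e^{k\varphi}|u|+\|e^{k\varphi}(\partial u-h)\|_{L^2(F')}+k^{-\nu}\|e^{k\varphi}h\|_{L^2(F')}+|y| .
$$
*Then*
$$
|y-\sigma y|\le\varepsilon m,\qquad \sup_Fe^{k\varphi}|u|\le\varepsilon m+C_\varepsilon|y| .
$$

*Proof.* Argue by contradiction and normalize. It suffices to consider a sequence of data with $k\to\infty$, $m=1$ and $y\to x$, and to prove:

- **(i)** $x=\sigma x$;
- **(ii)** if $x=0$, then $\sup_Fe^{k\varphi}|u|\to0$.

We pass to subsequences freely.

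**Step 1. The nonholomorphic part does not concentrate.** On a coordinate disc in $F'$, write $\varphi=\operatorname{Re}\Phi$ with $\Phi$ holomorphic. Let $b\,dz=e^{k\Phi}(\partial u-h)$. Then
$$\partial_{\bar z}b=\tfrac14e^{k\Phi}u\mu,\qquad |e^{k\Phi}u|\le1 .$$
So $b$ is a holomorphic function plus a Cauchy transform bounded by $C\int|z-\zeta|^{-1}d|\mu|(\zeta)$, the integral being over the disc.

Put $t=\kappa/3$ and choose $q>2$ with $(1-t)q<2$. The conjugate exponent satisfies $tq'<\kappa$. Hölder's inequality gives
$$
\Bigl(\int\frac{d|\mu|(\zeta)}{|z-\zeta|}\Bigr)^q\le
\Bigl(\int\frac{d|\mu|(\zeta)}{|z-\zeta|^{tq'}}\Bigr)^{q/q'}
\int\frac{d|\mu|(\zeta)}{|z-\zeta|^{(1-t)q}} .
$$
The first factor is bounded and the second is locally integrable in $z$. Thus the Cauchy transform is bounded in $L^q$. The holomorphic part is then bounded in $L^2$, and hence locally uniformly.

Therefore $e^{k\varphi}(\partial u-h)$ is bounded in $L^q$ on a fixed neighbourhood of $F$. Its $L^2$ norm on subsets of that neighbourhood tends to zero with their area, uniformly in $k$.

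**Step 2. Rescaling.** Let $\psi_k$ be conformal embeddings into $X$ of discs that exhaust the $w$-plane, with $\psi_k(0)\in F$. Suppose that their derivatives tend to zero locally uniformly, and that for a fixed integer $n\ge1$,
$$k\varphi(\psi_k(w))=k\varphi(\psi_k(0))+\operatorname{Re}w^n .$$
Put
$$\tilde u_k=e^{k\varphi(\psi_k(0))}u\circ\psi_k,\qquad \tilde h_k=e^{k\varphi(\psi_k(0))}\psi_k^*h .$$

On each compact set, $|\tilde u_k|\le e^{-\operatorname{Re}w^n}$ for large $k$. Also $\Delta\tilde u_k=\tilde u_k\mu_k$, where $\mu_k(A)=\mu(\psi_kA)$. The Frostman constants of $\mu_k$ tend to zero on compact sets. Hence, on each fixed disc, $\tilde u_k$ is a harmonic function plus a logarithmic potential that tends uniformly to zero.

A subsequence therefore converges locally uniformly to a real harmonic function $\tilde u$ on $\mathbb C$. The $L^2$ norm of a 1-form is conformally invariant, so Step 1 gives $\partial\tilde u_k-\tilde h_k\to0$ in $L^2_{\rm loc}$. Thus
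$$
|\tilde u|\le e^{-\operatorname{Re}w^n},\qquad \partial\tilde u=\lim\tilde h_k\quad\text{in distributions}. \tag{8}
$$
In particular, if $\tilde h_k\to0$, then $\tilde u$ is constant, and the bound in (8) forces $\tilde u=0$.

**Step 3. Proof of (i).** Let $p\in Z\cap F$ and $N=N_p$. The holomorphic form $e^{k\varphi(p)+kz^N}h$ has $L^2(B_p)$ norm at most $k^\nu$. Cauchy's estimates give, for $|z|\le r_0/2$,
$$
e^{k\varphi(p)+kz^N}h=\Bigl(\sum_{a=1}^{N-1}k^{a/N}y_{p,a}z^{a-1}+O(k^\nu|z|^{N-1})\Bigr)dz. \tag{9}
$$
Apply Step 2 with $z=k^{-1/N}w$ and $n=N$. The remainder in (9) becomes $O(k^{\nu-1}|w|^{N-1})\,dw$, which tends to zero. Hence
$$
\partial\tilde u=e^{-w^N}\sum_{a=1}^{N-1}x_{p,a}w^{a-1}dw .
$$

By (8), $\tilde u$ tends to zero along each ray $w=\zeta t$, $t\to+\infty$, with $\zeta^N=1$. Integrating $d\tilde u=2\operatorname{Re}\partial\tilde u$ along that ray gives
$$
0=\tilde u(0)+\sum_{a=1}^{N-1}\bigl(c_{p,a}x_{p,a}+c_{p,N-a}\overline{x_{p,N-a}}\bigr)\zeta^a .
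$$
This polynomial in $\zeta$ has degree less than $N$ and has $N$ roots. All its coefficients vanish, which proves (i).

**Step 4. Proof of (ii).** Assume $x=0$. Let $\xi_k\in F$ converge to $\xi$. We show that $(e^{k\varphi}u)(\xi_k)\to0$ along a subsequence. There are three cases.

*Case A: $\xi=p\in Z$ and $k^{1/N}z(\xi_k)$ is bounded.* In Step 3 we now have $\tilde h_k\to0$. So $\tilde u=0$, and locally uniform convergence gives the claim.

In the other two cases, let $\psi_k$ be the local inverse of $w=k\int_{\xi_k}\omega$, and take $n=1$. Then
$$|e^w\tilde h_k/dw|=k^{-1}|e^{k\varphi}h/\omega|\circ\psi_k .$$
It suffices to check that Step 2 applies and that this quantity tends to zero locally uniformly. For then $(e^{k\varphi}u)(\xi_k)=\tilde u_k(0)\to0$.

*Case B: $\xi\notin Z$.* The maps $\psi_k$ are defined on discs of radius comparable to $k$ and have derivative $O(1/k)$. Near $\xi$ we have $|e^{k\varphi}h/\omega|\le Ck^\nu$. The quantity is therefore $O(k^{\nu-1})$.

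*Case C: $\xi=p\in Z$, and $z_k=z(\xi_k)$ satisfies $k^{1/N}|z_k|\to\infty$.* Here
$$\psi_k(w)=z_k\bigl(1+w/(kz_k^N)\bigr)^{1/N},\qquad |w|<k|z_k|^N/2 .$$
Its derivative tends to zero, and $|\psi_k|$ is comparable to $|z_k|$. By (9), the quantity is at most
$$
C\sum_{a=1}^{N-1}(k^{1/N}|z_k|)^{a-N}+Ck^{\nu-1}\longrightarrow0 .\qquad∎
$$

## 6. Proof of Theorem 3

Suppose that the dimension $\delta$ in Corollary 5 is positive. We use the operators of §4.1 with $L=K$. For $u\in E_{k_j}$, define
$$
\alpha=W_j\partial u,\qquad f=P_j\alpha=W_jh,\qquad y=S_{k_j}h ,
$$
where $h\in\mathcal H_{k_j}$. These depend on $u$ through bounded, real-linear, equivariant maps. Put
$$
\mathcal N(u)^2=\sum_{\gamma\in\Gamma}\ \sup_{\gamma F}e^{2k_j\varphi}|u|^2 .
$$
This is finite by (3). In what follows, constants are independent of $j$ and $u$.

**Step 1. Discarding a small submodule.** Let $R^\eta$ be the projection onto the spectral subspace for $[0,\eta]$ of the modulus of $J|_{\mathcal H_0}$. Since $J$ is injective on $\mathcal H_0$, we have $\operatorname{tr}R^\eta\to0$ as $\eta\to0$. By Lemma 7, we can fix $\eta>0$ such that for all large $j$,
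$$\operatorname{tr}Q_j^\eta+\operatorname{tr}Q^\eta+\operatorname{tr}R^\eta\le\delta/4 .$$
Define
$$
E_j'=\{u\in E_{k_j}:\ Q_j^\eta\alpha=0,\ Q^\eta f=0,\ R^\eta f=0\}.
$$
The three conditions take values in a real module of dimension at most $\delta/2$. So $\dim E_j'\ge\delta/2$. From now on $u\in E_j'$.

**Step 2. The holomorphic part is controlled by its coefficients.** Since $D_jf=0$, we have $\|Df\|\le\tau_j\|f\|$. Together with $Q^\eta f=0$, this gives $\|f-Pf\|\le\tau_j\|f\|/\eta$. The condition $R^\eta f=0$ gives $\|JPf\|\ge\eta\|Pf\|$. By (5), it follows that $\|J_{k_j}h\|\ge(\eta-o(1))\|f\|$. Hence, for large $j$,
$$
\|f\|\le C\|J_{k_j}h\|\le Ck_j^\nu\|y\|. \tag{10}
$$

**Step 3. The nonholomorphic part is controlled by $\mathcal N(u)$.** The vector $e=\alpha-f$ lies in the spectral subspace where $|D_j|>\eta$. So $w=D_j(D_j^*D_j)^{-1}e$ is well defined, with
$$D_j^*w=e,\qquad\|w\|\le\|e\|/\eta .$$
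The elliptic estimate for $D^*$ and the boundedness of $\tau_j$ give $\|w\|_{H^1}\le C\|e\|$.

In distributions, $D_j\alpha=W_j\bar\partial\partial u$. By (2), this is a measure whose total variation is at most $Ce^{k_j\varphi}|u|\,|\mu|$. Also $\|e^{k_j\varphi}u\|_{L^2(|\mu|)}\le C\mathcal N(u)$. Approximating $w$ in $H^1$ by test sections and using (1), we obtain
$$
\|e\|^2=\langle\alpha,D_j^*w\rangle\le C\int e^{k_j\varphi}|u||w|\,d|\mu|\le C\mathcal N(u)\|w\|_{H^1}.
$$
Therefore
$$
\|\alpha-f\|\le C\mathcal N(u). \tag{11}
$$

**Step 4. Summing the local estimates.** Apply Proposition 10 to $e^{k_j\chi(\gamma)}(u\circ\gamma,\gamma^*h)$ for each $\gamma\in\Gamma$. Call the corresponding quantity $m_\gamma$. The sets $\gamma F'$ have bounded overlap, and finitely many translates of $F$ cover $F'$. By (10) and (11),
$$
\Bigl(\sum_\gamma m_\gamma^2\Bigr)^{1/2}\le C\bigl(\mathcal N(u)+\|\alpha-f\|+k_j^{-\nu}\|f\|+\|y\|\bigr)\le C(\mathcal N(u)+\|y\|).
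$$
For each $\varepsilon>0$ and all large $j$, we therefore have
$$
\mathcal N(u)\le C\varepsilon(\mathcal N(u)+\|y\|)+C_\varepsilon'\|y\|,\qquad
\|y-\sigma y\|\le C\varepsilon(\mathcal N(u)+\|y\|),
$$
with $C$ independent of $\varepsilon$. Use one small $\varepsilon$ in the first inequality, and then arbitrary $\varepsilon$ in the second. This gives, uniformly on $E_j'$,
$$
\mathcal N(u)\le C\|y\|,\qquad\|y-\sigma y\|\le o(1)\|y\|. \tag{12}
$$

**Step 5. The contradiction.** By (12), the map $u\mapsto y$ is injective on $E_j'$. Let $Y_j$ be the closure of its image. It is a real submodule of $\mathcal J$, contained in $G_j$. By (D1),
$$\dim Y_j\ge\delta/2 .$$
The second inequality of (12) extends to $Y_j$ by continuity.

Let $y_j\in Y_j$ be a bounded sequence, and let $y$ be a weak subsequential limit. Then $y=\sigma y$ by (12), and $\mathcal B(y,y)=0$ by Proposition 9. By (7), $y=0$. So every bounded sequence $y_j\in Y_j$ tends weakly to zero.

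Let $\Theta_j$ be the real orthogonal projection onto $Y_j$. By (D3),
$$\dim Y_j=\sum_b\operatorname{Re}\langle\Theta_jb,b\rangle ,$$
where $b$ runs over a fixed finite set: one coordinate vector for each orbit in $I$, and $i$ times that vector. Each sequence $\Theta_jb$ tends weakly to zero. Hence $\dim Y_j\to0$, a contradiction.

Thus $\delta=0$, and so $E_0=0$. The real and imaginary parts of any $H^1$ solution lie in $E_0$. This proves Theorem 3, and with it Theorem 1. ∎

## 7. Proof of Corollary 2

**(a)** We recall the standard argument; see [K, Gr]. The Floquet transform writes $H$ as a direct integral of operators $H(\theta)$ over the $d$-torus. These have compact resolvent, and their forms depend analytically on $\theta$.

Locally, each band function $\lambda_n(\theta)$ is a root of a monic polynomial with real-analytic coefficients. It is therefore real analytic on an open set of full measure. If it were constant on a component of that set, $H$ would have an eigenvalue, contrary to Theorem 1. So $\nabla\lambda_n\ne0$ almost everywhere, and preimages of null sets under $\lambda_n$ are null. The spectral projection of $H$ for every null set therefore vanishes.

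**(b)** Take $X=\overline\Omega$, $a=\sqrt{\det A}$ and $g=\rho A^{-1}$. The map $u\mapsto w=a^{1/2}u$ is unitary from $L^2(\rho\,dx)$ to $L^2(\mathrm{vol}_g)$. With $\ell=\frac12\log a$,
$$
A\nabla u\cdot\nabla\bar u=\frac Aa\nabla w\cdot\nabla\bar w-\frac Aa\nabla\ell\cdot\nabla|w|^2+\Bigl(\frac Aa\nabla\ell\cdot\nabla\ell\Bigr)|w|^2 .
$$
The first term integrates to the Dirichlet integral of $g$. After integration by parts, the other two give a bounded potential and a bounded boundary density. Together with $V/a$ and the Robin term, they form a real periodic Frostman measure. Part (a) now applies.

**(c)** A closed surface with infinite fundamental group has positive first Betti number. Its fundamental group therefore maps onto $\mathbb Z$, and Theorem 1 applies. ∎
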